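\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\code}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\St}{\widetilde S}
\newcommand{\head}[1]{\smallskip\noindent\textbf{#1}}

\title{Reed-Muller Codes Match Random Linear Codes on the BEC: Constant Overhead and the Exact Rank Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take a Reed-Muller code of length $N$, dimension $K$ and constant rate, and reveal the bits of a codeword in random order. Earlier work shows that $K+N/(\log N)^{\Theta(1)}$ bits determine the codeword. We prove that $K+O(1)$ bits suffice. More precisely, the corank of $K+t$ random columns of the generator matrix has the same limit law as the corank of a uniformly random binary matrix. Thus $K$ random positions form an information set with probability tending to $0.2887\ldots$, and the expected number of bits needed is $K+1.6066\ldots+o(1)$. On the binary erasure channel, throughout the transition window, the block error probability agrees with that of a random linear code up to $o(1/\sqrt N)$, and every linear code with two more information bits is worse. The main step shows that, near capacity, every nonzero codeword hidden by the erasures occupies almost exactly half of them.
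\end{abstract}

\section{Introduction}
Let a binary linear code of length $N$ and dimension $K$ be used on the binary erasure channel (BEC). The receiver needs at least $K$ unerased bits, and the number it needs beyond $K$ is called the \emph{overhead}. A random linear code has expected overhead close to $1.6$ bits at every large length. Reed-Muller (RM) codes have long been believed to behave like random codes on this channel \cite{carlet,didier}; see also the simulations in \cite{mondelli}.

The known bounds are far from this belief. Kudekar et al.\ \cite{kudekar} proved that RM codes of constant rate achieve capacity, which means that their overhead is $o(N)$. The quantitative versions we know of, such as that of Pfister, Sprumont and Z\'emor \cite{psz}, save a power of $\log N$. A saving of $N^{\Omega(1)}$ is posed as a conjecture in \cite{blasiok}. Rates tending to $0$ or $1$ are treated in \cite{asw,bhss}, and general symmetric channels in \cite{rp,as}.

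Hassani, Kudekar, Ordentlich, Polyanskiy and Urbanke \cite{hassani}, building on Tillich and Z\'emor \cite{tz}, showed that the block error probability of RM codes rises from near $0$ to near $1$ in a window of width $N^{-1/2+o(1)}$. Their method does not locate the window. They asked for a gap to capacity of $O(1/\sqrt N)$, which corresponds to overhead $O(\sqrt N)$, and proposed to reach it through the EXIT function.

In this paper we determine the overhead exactly in the limit. It is $O(1)$, and its distribution and mean converge to those of a random linear code. The probability that it exceeds a large $t$ is $2^{-(1+o(1))t}$, for $t$ almost as large as the minimum distance. This is much finer than a statement about the gap to capacity or the dispersion, since the fluctuations of the channel hide any overhead that is $o(\sqrt N)$. In algebraic terms, interpolating a polynomial over $\F$ of degree about $m/2$ from random points of $\F^m$ is asymptotically a uniformly random linear system, as far as rank is concerned.

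The proof does not estimate a transition width. We study the codewords that vanish on the received positions, and show that they all have the weight that a random code would predict. Applied to the code and to its dual, this fact determines the rank law. The difficulty is that RM codes have far more words of atypical weight than random codes do, for example the words supported on a hyperplane. We use an entropy argument to show that an atypical word would have to be essentially supported on a set that is \emph{independent} of the erasures, and we then rule out such sets by symmetry.

Our results concern erasures and rates bounded away from $0$ and $1$. We make no claim about the binary symmetric channel (BSC), which \cite{hassani} also considers.

\section{Preliminaries}
\noindent\textbf{Reed-Muller Codes.}
The code $\RM(s,\ell)$ consists of the polynomials of degree at most $s$ on $\F^\ell$. We write $R(s,\ell)$ for its rate. It is invariant under affine bijections, and its dual is $\RM(\ell-s-1,\ell)$. Its restriction to an affine hyperplane is $\RM(s,\ell-1)$, and its words supported on a hyperplane form a copy of $\RM(s-1,\ell-1)$.

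Throughout, $m\to\infty$ and $\code=\RM(r,m)$ with $r=m/2+O(\sqrt m)$. Equivalently, the rate $R=K/N$, where $N=2^m$, stays away from $0$ and $1$. The minimum distance is $d_{\min}=2^{m-r}=N^{1/2+o(1)}$. Put
\[
\delta=2^{-m}\binom mr=\Theta(m^{-1/2}).
\]
We have $R(s,\ell)-R(s-1,\ell)=2^{-\ell}\binom\ell s$ and $R(s,\ell-1)-R(s,\ell)=2^{-\ell}\binom{\ell-1}s$. Hence, for $0\le j,k\le(\log m)^{O(1)}$,
\begin{equation}\label{eq:rate}
R(r-j,m-k)=R+(k/2-j)\delta+o(\delta).
\end{equation}

\head{Erasures.}
A set is \emph{$p$-random} if it contains each point independently with probability $p$. For a set $S$ of received positions let
\[
W(S)=\{c\in\code: c|_S=0\},\qquad d(S)=\dim W(S).
\]
Decoding fails when $d(S)>0$, and $P_{\rm MAP}(\epsilon)$ denotes the probability of this event on the BEC($\epsilon$). We write $|c|$ for the Hamming weight. The support of a subspace $U$ is the union of the supports of its words. It satisfies
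\begin{equation}\label{eq:supp}
|\supp U|=2^{1-\dim U}\sum_{c\in U}|c|.
\end{equation}

\head{Entropy.}
Entropies and divergences are in bits, and $h$ is the binary entropy function. For a random set $A$, the symbol $X_A$ stands for the pair $(A,X|_A)$. Let $X$ be any random binary vector, $U$ any side information, and $B$ an independent $a$-random set. The area theorem \cite{area} states that
\begin{equation}\label{eq:area}
H(X|U)=\int_0^1\sum_i H(X_i\,|\,U,X_{B\setminus i})\,da.
\end{equation}
Let $f$ and $f'$ be the conditional means of $(-1)^{X_i}$ given $U$ and given $(U,U')$. Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\E(f'-f)^2\le 2\,[H(X_i|U)-H(X_i|U,U')].
\end{equation}

\head{Sharp Thresholds.}
Let $u(p)$ be the probability that a $p$-random subset of $\F^\ell\setminus\{0\}$ lies in a given decreasing family that is invariant under $\mathrm{GL}(\ell,2)$. The theorem of Friedgut and Kalai \cite{fk} gives, uniformly in $p\in(0,1)$,
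\begin{equation}\label{eq:fk}
-u'\ge \Omega(\ell)\,u(1-u).
\end{equation}
For $p$ bounded away from $0$ and $1$, the theorem of Bourgain and Kalai \cite{bk}, in the form applied to RM codes in \cite{kudekar}, gives
\begin{equation}\label{eq:bk}
-u'\ge \Omega(\ell\log\ell)\,u(1-u).
\end{equation}
The next lemma is a quantitative form of the argument of \cite{kudekar}.

\begin{lemma}\label{lem:corank}
The words of $\RM(s,\ell)$ that vanish on a $p$-random set form a space of expected dimension at most $2^\ell[(R(s,\ell)-p)_++O(1/\ell)]$.
\end{lemma}
\begin{proof}
Let $u(p)$ be the probability that the bit at $0$ is not determined by the other received bits. By \eqref{eq:area}, the expected dimension divided by $2^\ell$ is
\[
\int_p^1u=R(s,\ell)-p+\int_0^p(1-u).
\]
By \eqref{eq:fk}, the left integral is $O(1/\ell)$ if $u(p)\le\frac12$, and the right integral is $O(1/\ell)$ otherwise.
\end{proof}

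\head{Small Subcodes.}
The following estimate is of the kind supplied by Wei's generalized Hamming weights \cite{wei}, which were used for a similar purpose in \cite{psz}. Put $k_0=\lceil3\sqrt{m\ln m}\,\rceil$ and $D_0=2^{m-k_0}/m^3$.

\begin{lemma}\label{lem:wei}
For large $m$, every subspace $U\subseteq\code$ with $\dim U\le D_0$ has $|\supp U|\ge m^3\dim U$.
\end{lemma}
\begin{proof}
Let $y\ge1$ and $\xi=\log_2(1+y)\ge1$. We claim that, for all $r$ and $m$, a subspace of $\RM(r,m)$ with support size $n$ has dimension at most $y^{r-m}n^\xi$. This is clear for $m=0$. In general, split the support between two parallel hyperplanes, in parts of sizes $n_0\le n_1$, and restrict to the hyperplane holding $n_0$. By induction, the image and the kernel have total dimension at most $y^{r-m}(yn_0^\xi+n_1^\xi)$. The claim follows because $(n_0+n_1)^\xi-n_1^\xi\ge(2^\xi-1)n_0^\xi=yn_0^\xi$.

We may assume that $n=|\supp U|\le2^{m-k_0}$. Take $y=e^{2z}$ with $z=(k_0+m-2r)/m$. Then $n^{\xi-1}\le(e^z\cosh z)^{m-k_0}$, so $\dim U\le ne^{-mz^2/2}\le n/m^3$.
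\end{proof}

\head{Comparison with a Hyperplane.}
The next two lemmas follow the method of Reeves and Pfister \cite{rp}. We give proofs because we need inputs that are not uniform on a linear code. In both lemmas $V=\F^\ell$, $i\in V$, and $F$ is a hyperplane through $i$.

\begin{lemma}\label{lem:var}
Let $X\in\F^V$ have an affine-invariant law, and let $Y$ be its output through a memoryless channel. Let $f$ and $f^F$ be the conditional means of $(-1)^{X_i}$ given $Y_{V\setminus i}$ and given $Y_{F\setminus i}$. Then $\E\Var(f|X)\le2\,\E(f-f^F)^2$.
\end{lemma}
\begin{proof}
Given $X$, the outputs are independent, so $f$ has an orthogonal (Efron-Stein) decomposition $\sum_{Q\subseteq V\setminus i}f_Q$. Also,
\[
\E[(f-f^F)^2|X]\ge\sum_{Q\not\subseteq F}\E[f_Q^2|X].
\]
A nonempty $Q$ lies in at most half of the hyperplanes through $i$. Average over $F$, noting that $\E(f-f^F)^2$ does not depend on $F$.
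\end{proof}

Let $\mathsf W(a_1,a_2)$ be the channel that reveals its input with probability $a_1$, passes it through a BSC($\frac14$) with probability $a_2$, and erases it otherwise. The receiver is told which case occurred.

\begin{lemma}\label{lem:noisy}
Suppose that $a_1$ and $1-a_1-a_2$ are bounded away from $0$, and that $\mathsf W(a_1,a_2)$ has capacity at least $R(r,\ell)$. Then every random $X\in\RM(r,\ell)$, with output $Y$, satisfies $H(X|Y)=O(2^\ell\ell^{-1/2}\log\ell)$.
\end{lemma}
\begin{proof}
The quantity $H(X|Y)$ is concave in the law of $X$ and is unchanged when a fixed codeword is added to $X$. So we may take $X$ uniform.

For $\alpha\in[0,1]$, let $Y^\alpha$ keep each coordinate of $Y$ with probability $\alpha$. For $\alpha\in[1,2]$, let it consist of $Y$ and, with probability $\alpha-1$ each, the bits of $X$. Put $I_V(\alpha)=I(X;Y^\alpha)/|V|$, and define $I_F$ in the same way for the restriction to $F$. Differentiating as in the area theorem,
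\[
I_V'(\alpha)=\begin{cases}I(X_i;Y_i\,|\,Y^\alpha_{V\setminus i}),&\alpha<1,\\ H(X_i\,|\,Y_i,Y^\alpha_{V\setminus i}),&\alpha>1.\end{cases}
\]
Each expression is an average over the three cases of the channel at $i$. No term decreases when $V$ is replaced by $F$, and one term, of weight $\Omega(1)$, is $H(X_i|Y^\alpha_{V\setminus i})$.

Let $f$ be as in Lemma~\ref{lem:var} for $Y^\alpha$, and let $M(\alpha)=\E f^2$, which is nondecreasing. By linearity, $(-1)^{X_i}f$ is independent of $X$, and its mean is $M$. Hence $\Var(f|X)=M(1-M)$. Lemma~\ref{lem:var} and \eqref{eq:pinsker} give $M(1-M)=O(I_F'-I_V')$, and so
\[
\int_0^2M(1-M)=O\big(R(r,\ell-1)-R(r,\ell)\big)=O(\ell^{-1/2}).
\]
Now $H(X|Y)/|V|=I_V(2)-I_V(1)$ with $I_V(2)=R(r,\ell)$. If $M(1)\le\frac12$, integrate $I_V'\ge R(r,\ell)-M$ over $[0,1]$. Otherwise integrate $I_V'\le h((1-M)/2)$ over $[1,2]$ and use the concavity of $h$.
\end{proof}

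\section{Main Statement}
Order the $N$ positions uniformly at random. Let $S_n$ consist of the first $n$ positions, let $d_n=d(S_n)$, and let $\tau=\min\{n:d_n=0\}$. The corresponding $K\times n$ submatrix of a generator matrix has rank $K-d_n$, and the overhead is $\tau-K$.

\begin{theorem}\label{thm:main}
For RM codes with rate bounded away from $0$ and $1$, the following hold as $N\to\infty$.
\begin{enumerate}
\item[(i)] For fixed integers $t$ and $d\ge\max(0,-t)$,
\[
\Pr(d_{K+t}=d)\to2^{-d(d+t)}\frac{\prod_{i>d}(1-2^{-i})}{\prod_{i=1}^{d+t}(1-2^{-i})}.
\]
In particular, for $t\ge0$,
\[
\Pr(\tau\le K+t)\to\prod_{i>t}(1-2^{-i}).
\]
\item[(ii)] $\E\tau-K\to\gamma:=\sum_{i\ge1}(2^i-1)^{-1}=1.6066\ldots$
\item[(iii)] If $t\to\infty$ and $t\le N^{1/2-\kappa}$ for a fixed $\kappa>0$, then $\Pr(\tau>K+t)=2^{-(1+o(1))t}$.
\end{enumerate}
\end{theorem}

The limits in (i) and (ii) are the classical ones for uniformly random binary matrices \cite{kolchin}. The exponent $\frac12$ in (iii) cannot be raised, because one word of minimum weight is hidden with probability $2^{-O(d_{\min})}$. We derive Theorem~\ref{thm:main} from the following result, which is proved in Sections~\ref{sec:linear} and~\ref{sec:light}.

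\begin{theorem}\label{thm:weights}
Fix $\eta,\kappa>0$, and let $S$ be $p$-random with $p\ge R-o(\delta)$. For large $m$, with probability at least $1-\exp(-N^{1/2-\kappa})$, every nonzero $c\in W(S)$ satisfies
\[
\Big|\frac{|c|}N-\frac{1-R}2\Big|\le\eta.
\]
\end{theorem}

\head{Consequences for the BEC.}
Let $g(\epsilon)$ be the EXIT function, that is, the probability that a bit is not determined by the other outputs of the BEC($\epsilon$). Let $\Phi$ be the standard normal distribution function.

\begin{cor}\label{cor}
Fix $x\in\mathbb R$, let $\epsilon=1-R+x\sqrt{R(1-R)/N}$, and let $Z\sim\mathrm{Bin}(N,1-\epsilon)$. Then
\[
P_{\rm MAP}(\epsilon)=\Pr(Z<K)+(\gamma+o(1))\Pr(Z=K).
\]
Both $P_{\rm MAP}(\epsilon)$ and $g(\epsilon)$ tend to $\Phi(x)$. For large $N$, every linear code of length $N$ and dimension $K+2$ has a larger $P_{\rm MAP}(\epsilon)$ than $\code$.
\end{cor}

A code with a uniformly random generator matrix obeys the same expansion. The leading term alone gives the $O(1/\sqrt N)$ gap and the $O(1/\sqrt N)$ EXIT transition asked for in \cite{hassani}.

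\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix small $\eta,\kappa>0$. Put $M=\lfloor N/m^{3/4}\rfloor$ and $\beta=\exp(-N^{(1-\kappa)/2})$. The words of $\code^\perp$ supported in $S_n$ form a space $W^*_n$ of dimension
\[
\nu_n=n-K+d_n.
\]
Call $S_n$ \emph{good} if all nonzero words of $W(S_n)$ have weight within $\eta N$ of $(1-R)N/2$, and all nonzero words of $W_n^*$ have weight within $\eta N$ of $RN/2$.

Apply Theorem~\ref{thm:weights} to $\code$, and to $\code^\perp$ with the complementary set. An $(n/N)$-random set has size $n$ with probability at least $1/(N+1)$. Therefore, for $|n-K|\le M$, the set $S_n$ is good with probability at least $1-\beta$.

Call the step from $n$ to $n+1$ \emph{idle} if $d_{n+1}=d_n$, or equivalently $\nu_{n+1}=\nu_n+1$. This happens exactly when the new point lies outside $\supp W(S_n)$, and also exactly when it lies in $\supp W^*_{n+1}$. By \eqref{eq:supp},
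\begin{align}
\Pr(\text{idle}\,|\,S_n)&=2^{-d_n}+O(\eta),\label{eq:fwd}\\
\Pr(\text{idle}\,|\,S_{n+1})&=1-2^{-\nu_{n+1}}+O(\eta),\label{eq:bwd}
\end{align}
whenever the set we condition on is good. The right side of \eqref{eq:bwd} is at least $\frac13$ if $\nu_{n+1}\ge1$.

\emph{Part (i).} Fix $Q>|t|$. Since $d_{K-Q-1}>Q$, comparing \eqref{eq:fwd} and \eqref{eq:bwd} at $n=K-Q-1$ gives
\[
\Pr(\nu_{K-Q}\ge1)=O(2^{-Q}+\eta+\beta).
\]
Outside this event, $d_{K-Q}=Q$. For independent uniform columns in $\F^K$, the corank after $K-Q$ columns equals $Q$ with probability $1-O(2^{-Q})$, and \eqref{eq:fwd} holds with no error term. Couple the next $Q+t$ steps of the two processes. The two laws of $d_{K+t}$ then differ in total variation by $O(2^{-Q}+Q\eta+Q\beta)$. Let $m\to\infty$, then $\eta\to0$, then $Q\to\infty$.

\emph{Parts (ii) and (iii).} Let $4\le d\le M$ and $K-d\le n<K$. Estimate $\Pr(d_n=d_{n+1}=d)$ from above by \eqref{eq:fwd} and from below by \eqref{eq:bwd}. This gives
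\[
\Pr(d_{n+1}=d)\le\tfrac14\Pr(d_n=d)+4\beta,
\]
and hence $\Pr(d_K=d)\le4^{-d}+6\beta$. Also $\Pr(d_K>M)\le\beta$, by Lemma~\ref{lem:corank} and McDiarmid's inequality for an $R$-random set.

If $S_K$ is good, a nonzero word of $W(S_K)$ survives each further step with probability at most $\frac12+O(\eta)$. Use a union bound over the fewer than $2^{d_K}$ words, capped at $1$. For all $t\ge0$ we get
\begin{equation}\label{eq:tail}
\Pr(\tau>K+t)\le O(1)\big(\tfrac12+O(\eta)\big)^t+O(N\beta).
\end{equation}
Together with (i) and dominated convergence, this proves (ii). It also gives the upper bound in (iii). For the lower bound, with probability at least $\frac12$ the set $S_K$ is good and $d_K\ge1$. A fixed nonzero word of $W(S_K)$ then survives $t\le\sqrt N$ steps with probability at least $(\frac12-O(\eta))^t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We have
\[
P_{\rm MAP}=\Pr(Z<K)+\sum_{t\ge0}\Pr(Z=K+t)\Pr(\tau>K+t).
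\]
The ratio $\Pr(Z=K+t)/\Pr(Z=K)$ is uniformly bounded and tends to $1$ for each fixed $t$. So the expansion follows from \eqref{eq:tail} and Theorem~\ref{thm:main}(ii). A linear code of dimension $K+2$ fails whenever $Z\le K+1$, and $\gamma<2$.

Finally, $g(\epsilon)=\E|\supp W(S)|/(\epsilon N)$, where $S$ is the received set. With high probability, the support is empty if $Z>K+N^{1/4}$. If $Z<K-N^{1/4}$, it has size $(\epsilon+o(1))N$, by Theorem~\ref{thm:weights} and \eqref{eq:supp}. The central limit theorem completes the proof.
\end{proof}

\section{Words of Linear Weight via Decoupling}\label{sec:linear}
This section contains the main argument.

\begin{prop}\label{prop:core}
Fix $\eta>0$ and let $p=R+o(\delta)$. Let $(c,S)$ be a random pair with $c\in W(S)$ and $|c|\ge\eta N$. Suppose that the law of $S$ has divergence at most $N/m^6$ from that of a $p$-random set. Then $\E|c|=(1-R)N/2+o(N)$.
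\end{prop}

We will construct a set $T$, independent of the erasures, such that $c$ is almost zero outside $T$ and balanced on the erased part of $T$. If $T$ has density $\theta$, then erasing $\Delta N$ more bits leaves about $\theta\Delta N$ bits of uncertainty in $c$. The next lemma shows that a fixed set can hold only $\theta^2\Delta N$ bits. This forces $\theta$ to be near $0$ or $1$.

\begin{lemma}\label{lem:fixed}
Let $p=R+o(\delta)$ and $\Delta=\delta/4$. Let $S^-$ be $(p-\Delta)$-random. Let $B'$ be an independent $b$-random set, with $b=O(\delta)$ chosen so that $S^-\cup B'$ is $(R+\delta)$-random. Uniformly over fixed sets $T$, with $\theta=|T|/N$,
\[
G(T):=\E\,d\big(S^-\cup(B'\setminus T)\big)\le\theta^2\Delta N+o(\delta N).
\]
\end{lemma}
\begin{proof}
The function $G$ is nondecreasing and affine-invariant. It is supermodular because rank is submodular. By Lemma~\ref{lem:corank}, $G(\F^m)\le\Delta N+o(\delta N)$.

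Next, $G(F)=o(\delta N)$ for every hyperplane $F$. To see this, restrict the vanishing space to the complement of $F$. The image consists of words of $\RM(r,m-1)$ that vanish on an $(R+\delta)$-random set. The kernel consists of words of $\RM(r-1,m-1)$ that vanish on a $(p-\Delta)$-random set. The two rates are $R\pm\delta/2+o(\delta)$, so Lemma~\ref{lem:corank} bounds both dimensions by $O(N/m)$ in expectation.

Among random sets with given marginals, a nested family maximizes the mean of a supermodular function \cite{lovasz}. That is, if $\Pr(i\in T')=u_i$, then
\[
\E\,G(T')\le\int_0^1G(\{i:u_i>y\})\,dy.
\]
For $e\in\{0,1\}$ let $F_e=\{x:x_1=e\}$, and let $T_e=T\cap F_e$ have density $\theta_e$ in $F_e$. Let $v$ be uniform in $F_0$. The map $x\mapsto x+x_1v$ fixes $F_0$ pointwise and translates $F_1$. Applying it to $T$ gives
\[
G(T)\le\theta_1G(T_0\cup F_1)+(1-\theta_1)G(T_0).
\]
Applying $x\mapsto x+v$ to $T_0\cup F_1$ gives
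\[
G(T_0\cup F_1)\le\theta_0G(\F^m)+(1-\theta_0)G(F_1).
\]
The lemma follows because $G(T_0)\le G(F_0)$ and $\theta_0\theta_1\le\theta^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
It suffices to prove the conclusion along a subsequence of any given subsequence. Applying a uniformly random affine bijection to $(c,S)$ preserves the hypotheses, so we assume that the law of $c$ is affine-invariant.

\head{Step 1: Choice of scale.}
Put
\[
L=\lceil\log_2m\rceil,\qquad j=L^6,\qquad s=r-j.
\]
Let $X^0$ be uniform on $\RM(s,m)$ and independent of everything else, and put $X=c+X^0$. For an affine subspace $V$ of codimension $k$, the number $\rho_k=H(X_V)/|V|$ depends only on $k$. It lies between $R(s,m-k)$ and $R(r,m-k)$, so $\rho_k=R+O(j\delta)$ for $k\le3j$, by \eqref{eq:rate}. Hence we can fix $k$ with
\begin{equation}\label{eq:k}
L^4\le k-2j<2L^4,\qquad\rho_{k+1}-\rho_k\le O(L^2\delta).
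\end{equation}
For this $k$, \eqref{eq:rate} gives
\begin{equation}\label{eq:rates}
\begin{aligned}
R(s,m-k)&=p+O(L^4\delta),\\
R(r,m-k)&=p+(1+o(1))j\delta.
\end{aligned}
\end{equation}

\head{Step 2: Decoupling.}
Partition $\F^m$ into $2^k$ \emph{blocks} by fixing the first $k$ variables. For a block $V$, let $\lambda_V$ be the class of $c|_V$ modulo $\RM(s,m-k)$. Let $\lambda$ be the list of all the $\lambda_V$.

A monomial of $c$ that contains at least $j$ of the first $k$ variables has degree at most $s$ on every block, so it does not affect $\lambda$. Counting the other monomials and using Hoeffding's inequality,
\[
H(\lambda)\le N\Pr\big(\mathrm{Bin}(k,\tfrac12)<j\big)\le Ne^{-L^2/6}\le N/m^6.
\]
The conditional law of $S$ given $\lambda$ therefore has average divergence at most $2N/m^6$ from the $p$-random law.

Marton's inequality \cite{marton} says that a law at divergence $D$ from a product law on $\{0,1\}^N$ can be coupled with it at expected Hamming distance at most $\sqrt{ND/2}$. Apply it for each value of $\lambda$. We obtain a $p$-random set $\St$ that is \emph{independent of $\lambda$} and has expected distance at most $N/m^3$ from $S$. Let $I$ be an independent uniform position. Since $c$ vanishes on $S$,
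\begin{equation}\label{eq:almost}
\Pr(c_I=1,\ I\in\St)\le m^{-3}.
\end{equation}
Thus describing $c$ on $\St$, or on a subset of $\St$, costs at most $Nh(m^{-3})=o(\delta N)$ bits of entropy. This remains true if the blocks are described separately.

Given $(c,\St)$, the vector $X_V$ is uniform on the coset $\lambda_V$. So, for each block $V$, the vector $X_V$ is independent of $\St$, and
\begin{equation}\label{eq:HX}
H(X_V)=R(s,m-k)|V|+H(\lambda_V).
\end{equation}

\head{Step 3: Labels.}
Let $B$ be an independent $a$-random set and put $A=\St\cup B$. For $i$ in a block $V$, write $x_i=(-1)^{X_i}$ and define
\begin{gather*}
f_i=\E[x_i\,|\,X_{(A\cap V)\setminus i}],\\
\phi_i=x_if_i,\qquad\bar\phi_i=\E[\phi_i\,|\,X_V].
\end{gather*}
Adding a word of $\RM(s,m-k)$ to $X_V$ preserves its law and leaves $\phi_i$ unchanged. Hence the \emph{label} $\bar\phi_i$ is a function of $\lambda$.

Apply Lemma~\ref{lem:var} and \eqref{eq:pinsker} to $X_V$ on the erasure channel. Then apply \eqref{eq:area} on $V$ and on a hyperplane of $V$. By \eqref{eq:k},
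\begin{equation}\label{eq:int1}
\int_0^1\E(\phi_I-\bar\phi_I)^2\,da=O(\rho_{k+1}-\rho_k)=O(L^2\delta).
\end{equation}

We next show that $X^0_V$ tells the decoder little. Put
\[
f_i^+=\E[x_i\,|\,X_{\St\cap V},\,X_{(B\cap V)\setminus i},\,X^0_V].
\]
If $X_V^0$ is omitted, this conditional mean equals $f_i$ whenever $i\notin\St$. So \eqref{eq:area} and \eqref{eq:pinsker} give
\begin{multline}\label{eq:int2}
\int_0^1\E\big[(f_I^+-f_I)^2\,\mathbf 1_{I\notin\St}\big]\,da\\
\le\frac2N\sum_VH(X_V^0\,|\,X_{\St\cap V})=O(L^4\delta).
\end{multline}
For the last bound, first describe $c$ on $\St\cap V$, which reveals $X^0=X+c$ there. Then use Lemma~\ref{lem:corank} and \eqref{eq:rates}.

Fix $a\in[0,L^5\delta]$ at which the integrands in \eqref{eq:int1} and \eqref{eq:int2} are both $O(1/L)$.

\head{Step 4: The limit law at one position.}
Write $\sigma_i=(-1)^{c_i}$. Along a subsequence, the law of $(\bar\phi_I,\sigma_I)$ given $I\notin\St$ converges weakly to the law of a pair $(\phi,\sigma)\in[-1,1]\times\{\pm1\}$. Since $\bar\phi_I$ is independent of the event $I\notin\St$, its unconditional law also converges to that of $\phi$.

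Let $\psi$ be continuous, let $i\notin\St$, and put $x_i^0=(-1)^{X^0_i}$, so that $\sigma_i=x_ix_i^0$. Given the data defining $f_i^+$, the sign $x_i$ equals $\pm1$ with probability $(1\pm f_i^+)/2$. The conditional mean of $(1-\phi_i)\psi(\phi_i,\sigma_i)$ is therefore
\[
\frac{1-f_i^2}2\big[\psi(f_i,x_i^0)+\psi(-f_i,-x_i^0)\big]+O(|f_i^+-f_i|).
\]
The main term is unchanged when both arguments of $\psi$ are negated. By the choice of $a$, we get in the limit
\[
\E[(1-\phi)\psi(\phi,\sigma)]=\E[(1-\phi)\psi(-\phi,-\sigma)].
\]
Let $q(\phi)=\Pr(\sigma=1\,|\,\phi)$. The last identity says that, almost surely:
\begin{itemize}
\item $\phi\ne-1$, and $q=\frac12$ when $\phi=0$;
\item given $|\phi|=y\in(0,1)$, we have $\phi=\pm y$ with probability $(1\pm y)/2$, and $q(-y)=1-q(y)$.
\end{itemize}
Define
\[
J=\E\log_2\frac1{q(\phi)}\in[0,\infty].
\]
Given $|\phi|=y<1$, the conditional mean of $\log_2(1/q)$ is a cross-entropy, so it is at least $h((1+y)/2)$. Hence
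\begin{equation}\label{eq:Jlow}
J\ge\E\,h\Big(\frac{1+\phi}2\Big)+\E\Big[\mathbf 1_{\phi=1}\log_2\frac1{q(\phi)}\Big].
\end{equation}

\head{Step 5: Further erasures create entropy.}
Let $0<\Delta=o(1)$, and thin $\St$ independently to a $(p-\Delta)$-random set $S^-$. We claim that
\begin{equation}\label{eq:forward}
\liminf\frac{H(c\,|\,S^-,\lambda)}{\Delta N}\ge J.
\end{equation}
Identify sets with their indicator vectors. The pairs $(\St_i,S_i^-)$ are i.i.d.\ and independent of $\lambda$. Therefore
\begin{align*}
H(c\,|\,S^-,\lambda)&\ge H(\St\,|\,S^-,\lambda)-H(\St\,|\,S^-,\lambda,c)\\
&\ge N\big[H(\St_I|S^-_I,\bar\phi_I)-H(\St_I|S^-_I,\bar\phi_I,\sigma_I)\big].
\end{align*}
The bracket is a conditional mutual information. Write it as an average of divergences over the values of $(\St_I,S_I^-)$, and keep only the value $(1,0)$, which has probability $\Delta$. The bracket is then at least $\Delta\,D(P_1\|P_0)$. Here $P_1$ and $P_0$ are the laws of $(\bar\phi_I,\sigma_I)$ given $I\in\St\setminus S^-$ and given $I\notin S^-$; they have the same first marginal.

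By \eqref{eq:almost}, $P_1$ converges to the law of $(\phi,1)$. Since $\Delta\to0$, $P_0$ converges to the law of $(\phi,\sigma)$. The divergence between these limits is $J$. Lower semicontinuity of divergence proves \eqref{eq:forward}.

\head{Step 6: The labels are $0$ or $1$.}
We estimate $H(\lambda_V)$ in two ways.

For the lower bound, let $H_\ell$ be the entropy of the class modulo $\RM(s,\ell)$ of the restriction of $c$ to an $\ell$-dimensional affine subspace. Thus $H_{m-k}=H(\lambda_V)$. Take $\Delta=p-R(s,m)=(1+o(1))j\delta$ in Step 5. To describe $c$, it suffices to give its class modulo $\RM(s,m)$, its values on $S^-$, and one word of $\RM(s,m)$ that vanishes on $S^-$. By \eqref{eq:almost} and Lemma~\ref{lem:corank},
\[
H(c\,|\,S^-)\le H_m+o(\delta N).
\]

The number $H_\ell$ is the joint entropy of the coefficients of the monomials with degree in $(s,r]$. Each such monomial survives at least $\ell-r$ of the $\ell$ restrictions that set one variable to zero. Shearer's inequality \cite{shearer} gives $(\ell-r)H_\ell\le\ell H_{\ell-1}$. For $m-k<\ell\le m$, this means that
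\[
2^{-(\ell-1)}H_{\ell-1}\ge\big(1-O(m^{-1/2})\big)2^{-\ell}H_\ell.
\]
Since $k=o(\sqrt m)$, we conclude from \eqref{eq:forward} that
\begin{equation}\label{eq:lamlow}
\liminf\frac{H(\lambda_V)}{j\delta|V|}\ge J.
\end{equation}

For the upper bound we use noisy observations. A bit whose sign has mean $y$ conveys
\[
\iota(y)=h(\tfrac12+\tfrac y4)-h(\tfrac14)
\]
bits through a BSC($\frac14$). The set $A$ is $a_1$-random with $a_1=p+O(L^5\delta)$. Choose $a_2$ so that $a_1+a_2\iota(0)=R(r,m-k)$. By \eqref{eq:rates}, $a_2=(1+o(1))j\delta/\iota(0)$.

Observe each bit of $X_V$ outside $A$ through a BSC($\frac14$), independently with probability $a_2/(1-a_1)$. Together with $X_{A\cap V}$, this is the output of $\mathsf W(a_1,a_2)$. By Lemma~\ref{lem:noisy}, it leaves $o(j\delta|V|)$ bits of entropy in $X_V$. The new observations are conditionally independent given $X_V$ and $A$, so their information is at most the sum of their individual informations. Hence
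\[
H(X_V|X_{A\cap V})\le a_2\sum_{i\in V}\E\,\iota(f_i)+o(j\delta|V|).
\]
On the other hand, by \eqref{eq:HX} and \eqref{eq:rates}, the left side is at least
\[
H(X_V)-a_1|V|=H(\lambda_V)+O(L^5\delta|V|).
\]
Average over the blocks, and note that $\iota(f_i)=\iota(\phi_i)$. With \eqref{eq:lamlow} we obtain
\begin{equation}\label{eq:Jup}
J\le\E\,\iota(\phi)/\iota(0).
\end{equation}

It remains to compare \eqref{eq:Jlow} and \eqref{eq:Jup}. Write $1-h((1+y)/2)=\sum_{n\ge1}w_ny^{2n}$, where $w_n>0$ and $\sum w_n=1$. Then
\begin{align*}
h((1+y)/2)&=\textstyle\sum_n w_n(1-y^{2n}),\\
\iota(y)&=\textstyle\sum_n w_n4^{-n}(1-y^{2n}).
\end{align*}
For $0<|y|<1$, the sequence $1-y^{2n}$ strictly increases while $4^{-n}$ strictly decreases. Chebyshev's sum inequality gives
\[
\iota(y)/\iota(0)<h((1+y)/2),
\]
which is a form of Mrs.\ Gerber's lemma \cite{wz}. Equality holds for $y\in\{0,1\}$. So \eqref{eq:Jlow} and \eqref{eq:Jup} force, almost surely,
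\[
\phi\in\{0,1\},\qquad\sigma=1\ \text{ when }\phi=1.
\]
Since $q=\frac12$ when $\phi=0$, we also get $J=\Pr(\phi=0)$.

\head{Step 7: Conclusion.}
Let $T=\{i:\bar\phi_i<\frac12\}$, which is a function of $\lambda$, and let $\theta=|T|/N$. By Step 6 and \eqref{eq:almost},
\begin{gather}
\E\theta\to J,\qquad\Pr(c_I=1,\ I\notin T)\to0,\label{eq:T}\\
\E|c|/N=(1-R)J/2+o(1).\label{eq:wt}
\end{gather}
Now take $\Delta=\delta/4$ in Step 5. Let $B'$ be as in Lemma~\ref{lem:fixed}, independent of everything else. Given $(S^-,\lambda,B')$, describe $c$ by its values on $S^-\cup(B'\setminus T)$ and by one word of $\code$ that vanishes on this set. By \eqref{eq:almost} and \eqref{eq:T}, the values cost at most
\[
Nh(m^{-3})+bNh(o(1))=o(\delta N)
\]
bits. Since $T$ is independent of $(S^-,B')$, the word costs at most $\E\,G(T)$ bits. Thus \eqref{eq:forward} and Lemma~\ref{lem:fixed} give $\E\theta\le\E\theta^2+o(1)$, that is,
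\[
\E[\theta(1-\theta)]\to0.
\]
But $|c|\ge\eta N$ and \eqref{eq:T} imply that $\theta\ge\eta/2$ with probability tending to $1$. Therefore $\E\theta\to1$, so $J=1$, and \eqref{eq:wt} is the claim.
\end{proof}

\section{Light Words via Sharp Thresholds}\label{sec:light}
Proposition~\ref{prop:core} creates a gap in the weights of $W(S)$. The words below the gap form a subspace of small support, and we show that $o(\delta N)$ further received bits remove it.

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
By monotonicity we may assume that $p\le R$ and $\eta<(1-R)/10$. Call a word \emph{light} if its weight is at most $\eta N$. Call a set $S$ \emph{regular} if each word of $W(S)$ is light or has weight within $\eta N$ of $(1-R)N/2$.

\head{The gap.}
Let $p'=R+o(\delta)$. For large $m$, a $p'$-random set is regular with probability at least $1-2\cdot2^{-N/m^6}$. Indeed, suppose that along a subsequence, with probability at least $2^{-N/m^6}$, the space $W(S)$ contains a word with
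\[
\eta<|c|/N<(1-R)/2-\eta.
\]
Condition on this event and select such a word. The resulting pair contradicts Proposition~\ref{prop:core}. Words with $|c|/N>(1-R)/2+\eta$ are excluded in the same way.

Let $U(S)$ be the span of the light words of $W(S)$. The sum of two light words has weight at most $2\eta N$. So if $S$ is regular, then every word of $U(S)$ is light, and $|\supp U(S)|\le2\eta N$ by \eqref{eq:supp}.

\head{Shrinking the light subspace.}
Put
\[
p_1=p-1/m,\qquad p_0=p_1-\delta/(\log m)^{1/4}.
\]
Let $u(p')$ be the probability that some light codeword with $c_0=1$ vanishes on a $p'$-random subset of $\F^m\setminus\{0\}$. This event is decreasing and invariant under $\mathrm{GL}(m,2)$. For a $p'$-random $S$,
\[
\E|\supp U(S)|=(1-p')u(p')N.
\]
By regularity, $u(p_0)\le\frac12$. So \eqref{eq:bk} gives
\[
u(p_1)\le\exp\big(-\Omega(\sqrt m\,(\log m)^{3/4})\big)=o(D_0/N).
\]
By Markov's inequality, the family of sets $S'$ with $\dim U(S')\le D_0/2$ has probability at least $\frac12$ at density $p_1$.

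Let $S$ be $p_1$-random. By the blowing-up lemma \cite{marton}, $S$ is within Hamming distance $D_0/2$ of some $S'$ in this family, except with probability $\exp(-\Omega(D_0^2/N))=\exp(-N^{1-o(1)})$. Suppose that $S$ is also regular. Then the words of $U(S)$ that vanish on $S'\setminus S$ are light words of $W(S')$. Hence
\[
\dim U(S)\le\dim U(S')+|S'\setminus S|\le D_0.
\]

\head{Removing it.}
Fix such an $S$, and add every position to it at an independent exponential time of rate $1$. While the surviving part of $U(S)$ has dimension $D\ge1$, this dimension drops at rate at least
\[
\omega_D=\max(d_{\min},m^3D),
\]
by Lemma~\ref{lem:wei}. The time $\zeta$ at which it reaches $0$ is thus dominated by a sum of independent exponential variables with rates $\omega_D$, $1\le D\le D_0$. We have $\sum_D1/\omega_D\le m^{-2}$. With $z=d_{\min}/2$,
\begin{align*}
\Pr(\zeta>1/m)&\le e^{-z/m}\prod_D(1-z/\omega_D)^{-1}\\
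&\le e^{-z/m+2z/m^2}=\exp(-N^{1/2+o(1)}).
\end{align*}
At time $1/m$ the enlarged set is $p'$-random for some $p'\le p$. Outside the exceptional events, its vanishing space lies in $W(S)$ and contains no nonzero light word. Since $S$ is regular, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{carlet} C.~Carlet and P.~Gaborit, ``On the construction of balanced Boolean functions with a good algebraic immunity,'' in \emph{Proc. IEEE ISIT}, 2005.
\bibitem{didier} F.~Didier, ``A new upper bound on the block error probability after decoding over the erasure channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.
\bibitem{mondelli} M.~Mondelli, S.~H. Hassani, and R.~Urbanke, ``From polar to Reed-Muller codes: A technique to improve the finite-length performance,'' \emph{IEEE Trans. Commun.}, vol.~62, 2014.
\bibitem{kudekar} S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D. Pfister, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke, ``Reed-Muller codes achieve capacity on erasure channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, 2017.
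\bibitem{psz} H.~D. Pfister, O.~Sprumont, and G.~Z\'emor, ``From bit to block: Decoding on erasure channels,'' arXiv:2501.05748, 2025.
\bibitem{blasiok} J.~B{\l}asiok, P.~Lou, A.~Rosen, and M.~Sudan, ``Expanders meet Reed-Muller: Easy instances of noisy $k$-XOR,'' arXiv:2604.04188, 2026.
\bibitem{asw} E.~Abbe, A.~Shpilka, and A.~Wigderson, ``Reed-Muller codes for random erasures and errors,'' \emph{IEEE Trans. Inf. Theory}, vol.~61, 2015.
\bibitem{bhss} S.~Bhandari, P.~Harsha, R.~Saptharishi, and S.~Srinivasan, ``Vanishing spaces of random sets and applications to Reed-Muller codes,'' ECCC TR22-075, 2022.
\bibitem{rp} G.~Reeves and H.~D. Pfister, ``Reed-Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity,'' \emph{IEEE Trans. Inf. Theory}, vol.~70, 2024.
\bibitem{as} E.~Abbe and C.~Sandon, ``A proof that Reed-Muller codes achieve Shannon capacity on symmetric channels,'' in \emph{Proc. IEEE FOCS}, 2023.
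\bibitem{hassani} H.~Hassani, S.~Kudekar, O.~Ordentlich, Y.~Polyanskiy, and R.~Urbanke, ``Almost optimal scaling of Reed-Muller codes on BEC and BSC channels,'' in \emph{Proc. IEEE ISIT}, 2018, arXiv:1801.09481.
\bibitem{tz} J.-P. Tillich and G.~Z\'emor, ``Discrete isoperimetric inequalities and the probability of a decoding error,'' \emph{Combin. Probab. Comput.}, vol.~9, 2000.
\bibitem{area} A.~Ashikhmin, G.~Kramer, and S.~ten Brink, ``Extrinsic information transfer functions: Model and erasure channel properties,'' \emph{IEEE Trans. Inf. Theory}, vol.~50, 2004.
\bibitem{fk} E.~Friedgut and G.~Kalai, ``Every monotone graph property has a sharp threshold,'' \emph{Proc. Amer. Math. Soc.}, vol.~124, 1996.
\bibitem{bk} J.~Bourgain and G.~Kalai, ``Influences of variables and threshold intervals under group symmetries,'' \emph{Geom. Funct. Anal.}, vol.~7, 1997.
\bibitem{wei} V.~K. Wei, ``Generalized Hamming weights for linear codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~37, 1991.
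\bibitem{kolchin} V.~F. Kolchin, \emph{Random Graphs}. Cambridge Univ. Press, 1999, ch.~3.
\bibitem{lovasz} L.~Lov\'asz, ``Submodular functions and convexity,'' in \emph{Mathematical Programming: The State of the Art}. Springer, 1983.
\bibitem{marton} K.~Marton, ``A simple proof of the blowing-up lemma,'' \emph{IEEE Trans. Inf. Theory}, vol.~32, 1986.
\bibitem{shearer} F.~R.~K. Chung, R.~L. Graham, P.~Frankl, and J.~B. Shearer, ``Some intersection theorems for ordered sets and graphs,'' \emph{J. Combin. Theory Ser. A}, vol.~43, 1986.
\bibitem{wz} A.~D. Wyner and J.~Ziv, ``A theorem on the entropy of certain binary sequences and applications: Part I,'' \emph{IEEE Trans. Inf. Theory}, vol.~19, 1973.
\end{thebibliography}

\end{document}
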